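\documentclass{amsart}

\newcommand{\R}{\mathbb R}
\newcommand{\co}{\colon}
\newcommand\ga{\gamma}
\newcommand\ep{\varepsilon}
\newcommand\pd{\partial}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\A{\mathcal A}
\newcommand\K{\mathcal K}
\newcommand\M{\mathcal M}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{tprime}{Theorem \ref{t:main}'}

\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Similar projections and sections]{Symmetric convex bodies with similar projections or sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two origin-symmetric convex bodies in $\R^n$ are homothetic
if, for some $k$ with $3\le k<n$, their projections to each
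$k$-dimensional subspace are similar. The same is true for central sections.
No regularity of the bodies is assumed.
This solves a problem of Gardner and Vol\v ci\v c;
for $k=2$ the statement is known to be false.

For bodies without a center of symmetry we show that the ratio of similarity
does not depend on the subspace.
\end{abstract}

\maketitle

\section{Introduction}

The main result of this paper says that a symmetric convex body can be recovered
from the shapes of its projections, with no information about their sizes and positions.

\begin{theorem}\label{t:main}
Let $K,L\subset\R^n$ be convex bodies symmetric with respect to~0,
and let $3\le k<n$. Suppose that one of the following holds:
\begin{enumerate}
\item $K|H$ is similar to $L|H$ for every $H\in\Gr_k(\R^n)$;
\item $K\cap H$ is similar to $L\cap H$ for every $H\in\Gr_k(\R^n)$.
\end{enumerate}
Then $L=\lambda K$ for some $\lambda>0$.
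\end{theorem}

A \textit{convex body} is any compact convex set with nonempty interior.
We write $\Gr_k(\R^n)$ for the set of $k$-dimensional linear subspaces
and $K|H$ for the orthogonal projection of $K$ to~$H$.
Two sets are \textit{similar} if one is the image of the other under
a Euclidean isometry followed by a dilation.
The isometry and the dilation may depend on $H$ in an arbitrary way.

If the isometries are required to be translations, the statement is classical
and holds for $k=2$ as well, see Hadwiger \cite{Had} and Rogers \cite{Rog}.
Once rotations are allowed, it fails for $k=2$.
Petty and McKinney \cite{PM} found the pairs of bodies with support functions
$$
 |x|\exp\bigl(\pm q(x)/|x|^2\bigr),
$$
where $q$ is a small quadratic form. Their projections to any 2-plane
differ by a dilation and a rotation through the right angle.
Gardner and Vol\v ci\v c \cite{GV} showed that the bodies in such a pair
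need not even be affinely equivalent. Their work left open the case $k\ge3$,
which is Problem~3.1 in Gardner's book \cite{Gardner}.
Theorem~\ref{t:main} solves this problem.

\begin{remark}
Golubyatnikov \cite{Gol} obtained positive results on similar planar projections
under additional hypotheses, among them the absence of symmetries.
If all central hyperplane sections of a single body are similar to each other,
then the body is a ball, see Montejano \cite[\S3.2]{Mon}.
The linear analogue of the last statement is Banach's isometric conjecture,
recently proved by Lu and Yang \cite{LY}.
We do not treat pairs of bodies with linearly equivalent sections,
nor star bodies whose radial functions are merely continuous.
\end{remark}

The support function of $K|H$ and the gauge function of $K\cap H$
are the restrictions to $H$ of the corresponding functions of~$K$.
A similarity between origin-symmetric bodies is linear.
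Hence both parts of Theorem~\ref{t:main} are contained in the following statement.

\begin{tprime}
Let $V$ be a real inner product space and let $k$ be an integer, $3\le k<\dim V\le\infty$.
Let $\|\cdot\|_1$ and $\|\cdot\|_2$ be norms on~$V$.
Suppose that for every $H\in\Gr_k(V)$ some multiple of an orthogonal map of $H$
is an isometry from $(H,\|\cdot\|_2)$ to $(H,\|\cdot\|_1)$.
Then the two norms are proportional.
\end{tprime}

\subsection*{Non-symmetric bodies}
Without central symmetry the conclusion of Theorem~\ref{t:main} is false
even for congruent projections and even if negative homotheties are allowed,
see Zhang \cite{Zhang}. However, for $k\ge3$ dilations create no new examples.

\begin{theorem}\label{t:ratio}
Let $K,L\subset\R^n$ be convex bodies and $3\le k<n$.
Suppose that for every $H\in\Gr_k(\R^n)$ there is a similarity
with ratio $\lambda(H)$ sending $K|H$ to $L|H$.
Then $\lambda(H)$ does not depend on~$H$.

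The same holds for sections, provided that both bodies contain 0 in the interior
and the similarities fix~0.
\end{theorem}

Myroshnychenko and Ryabogin \cite{MR} proved that convex polytopes with congruent
$k$-dimensional projections, $2\le k<n$, coincide up to a translation and
the reflection in~0. Together with Theorem~\ref{t:ratio} this gives the following.

\begin{cor}
If two convex polytopes $K,L\subset\R^n$ of full dimension have similar projections
to every $H\in\Gr_k(\R^n)$, where $3\le k<n$, then $L=\lambda K+b$ for some
$\lambda\ne0$ and $b\in\R^n$.
\end{cor}

All these results follow from a theorem about functions on the unit sphere
$S\subset\R^{k+1}$. We always extend such functions to $\R^{k+1}\setminus\{0\}$
so that they are constant on rays from~0.
A function $f$ is \textit{semiconvex} if it is locally the sum of a convex
function and a smooth one, and \textit{semiconcave} if $-f$ is semiconvex.
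For $\xi\in S$ put $S_\xi=S\cap\xi^\perp$.

\begin{theorem}\label{t:functions}
Let $k\ge3$ and let $f,g\co S\to\R$ be even semiconvex functions.
Suppose that for every $\xi\in S$ there are a number $c(\xi)$ and an
orthogonal map $A$ of $\xi^\perp$ such that
\be\label{e:main}
 g(x)=f(Ax)+c(\xi) \qquad\text{for all $x\in S_\xi$}.
\ee
Then $g-f$ is constant.
\end{theorem}

The proof is a strong maximum principle for the function~$c$.
In Section~\ref{sec:var} we differentiate \eqref{e:main} with respect to~$\xi$.
Differentiation of isometries between sections is a technique of
Ivanov \cite[\S3]{Iva}, developed further in \cite{IMN}.
We need a version of it that holds at every hyperplane, although $f$ and $g$ are not smooth
and $A$ need be neither unique nor continuous in~$\xi$.
In Section~\ref{sec:tan} we compare the points where a hyperplane is tangent to
level sets of $f$ and~$g$.
In Section~\ref{sec:minimax} we construct a minimax function which turns this
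comparison into an inequality between $f$ and~$g$.
It is a variant of the graph selector of Chaperon, Sikorav and Viterbo,
see \cite{Cha} and, for Lipschitz data, \cite{Wei}.
Section~\ref{sec:max} contains the maximum principle and the proofs of the theorems.

\section{Variation of the hyperplane}
\label{sec:var}

We first list standard properties of the subdifferential $\pd f$
of a semiconvex function $f$ on~$S$, see \cite{Clarke}.
For $y\in S$ the set $\pd f(y)\subset y^\perp$ is nonempty and convex,
and it is a single point if and only if $f$ is differentiable at~$y$.
The graph of $\pd f$ over $S$ is compact.
One-sided directional derivatives exist and satisfy
\be\label{e:regular}
 f'(y;z)=\max_{p\in\pd f(y)}p\cdot z
 =\limsup_{y'\to y,\ s\downarrow0}\frac{f(y'+sz)-f(y')}{s}.
\ee
There is a constant $C$ such that
\be\label{e:semiconvex}
 f(y')\ge f(y)+p\cdot(y'-y)-C|y'-y|^2,\qquad y,y'\in S,\quad p\in\pd f(y).
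\ee
The set of points of $S$ where $f$ is not differentiable has $\sigma$-finite
$(k-1)$-dimensional Hausdorff measure \cite{AK}.
For a semiconcave $f$ we put $\pd f=-\pd(-f)$.
A point $y$ is \textit{critical} for $f$ if $0\in\pd f(y)$.
This word always refers to $f$ on the whole sphere and never to a restriction of~$f$.

If \eqref{e:main} holds, then $c(\xi)$ is the mean value of $g-f$ over $S_\xi$.
In particular $c$ is Lipschitz. By Funk's theorem, an even continuous function
is determined by these mean values, see \cite[\S3.4]{Groemer}.
So in Theorem~\ref{t:functions} it suffices to prove that $c$ is constant.

We call a pair $(f,g)$ of even functions \textit{admissible} if they are both semiconvex
or both semiconcave, and they satisfy \eqref{e:main} for all $\xi$ with a non-constant function~$c$.
We are going to show that admissible pairs do not exist.
Until this is done, $(f,g)$ denotes an arbitrary admissible pair.
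The pairs $(g,f)$, $(-f,-g)$ and $(-g,-f)$ are then admissible too,
with $-c$, $-c$ and $c$, respectively, in the role of~$c$.

Observe that $f$ is not constant on any of the spheres $S_\xi$.
Indeed, suppose that $f$, and hence $g$, is constant on $S_{\xi_0}$.
Take any $\xi$ and $A$ as in \eqref{e:main}.
As $k\ge3$, there is $x\in S_\xi$ such that both $x$ and $Ax$ are orthogonal to~$\xi_0$.
Then $c(\xi)=g(x)-f(Ax)=c(\xi_0)$, so $c$ is constant.

\medbreak

Fix $\xi\in S$ and let $H=\xi^\perp$.
Let $\A$ be the set of all $A\in O(H)$ satisfying \eqref{e:main}.
It is a coset of the compact group $G$ of orthogonal symmetries of $f|_H$.
For $y\in S_\xi$ define
$$
 J_f(y)=\{-\sigma y:\ \sigma\in\R,\ \sigma\xi\in\pd f(y)\},
$$
and define $J_g$ in the same way.
We say that $y$ is a \textit{tangency point} of $f$ and $H$ if $J_f(y)\ne\emptyset$.
In this case $J_f(y)$ is a segment, possibly degenerate, in the line $\R y$.
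It contains 0 if and only if $y$ is critical for~$f$.

Let $h_J(v)=\max_{z\in J}z\cdot v$ denote the support function, with $h_\emptyset=-\infty$.
For a semiconvex $f$, the minimax theorem and \eqref{e:regular} give
\be\label{e:support}
 h_{J_f(y)}(v)=\inf_{z\in H}f'\bigl(y;z-(v\cdot y)\xi\bigr),\qquad v\in H.
\ee
Taking $v=0$ we see that tangency points are determined by $f|_H$ and that they include
all extremum points of $f|_{S_\xi}$. The same follows for semiconcave functions by a change of sign.

To a tangency point $y$ of $f$ we associate the sets
\be\label{e:orbits}
 O=Gy,\qquad O'=\{A^{-1}y:A\in\A\}.
\ee
They consist of tangency points of $f$ and $g$, respectively. Both are symmetric with
respect to~0, and $g=f(y)+c(\xi)$ on~$O'$.
They are orbits of the symmetry groups of $f|_H$ and $g|_H$,
and we equip them with the invariant probability measures.
Every $A\in\A$ maps $O'$ onto $O$ and preserves the measure.

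\begin{lemma}\label{l:var}
Suppose that $f$ and $g$ are semiconvex. For every $v\in H$ there is $A_v\in\A$ such that
\be\label{e:var}
 h_{J_g(x)}(v)=h_{J_f(A_vx)}(v)+c'(\xi;v)\qquad\text{for all $x\in S_\xi$}.
\ee
\end{lemma}

\begin{proof}
Let $R_s$ be the one-parameter group of rotations with
$$
 R_s\xi=\xi+sv+O(s^2),\qquad R_sy=y-s(v\cdot y)\xi+O(s^2)\quad (y\in H).
$$
By dominated convergence $c'(\xi;v)$ exists and
\be\label{e:dc}
 c'(\xi;v)=\int_{S_\xi}\Bigl(g'\bigl(y;-(v\cdot y)\xi\bigr)-f'\bigl(y;-(v\cdot y)\xi\bigr)\Bigr)\,dy,
\ee
where $dy$ is the uniform probability measure.
Applying \eqref{e:main} to $R_s\xi$ we obtain $A_s\in O(H)$ such that
$g\circ R_s=f\circ R_s\circ A_s+c(R_s\xi)$ on~$S_\xi$.
In particular $f\circ A_s-f\circ A=O(s)$ uniformly on $S_\xi$, for $A\in\A$.

Since $f$ is Lipschitz, the map $B\mapsto f\circ B$ from $O(H)$ to $L^2(S_\xi)$ is $C^1$.
The kernel of its differential at the identity is the Lie algebra of~$G$.
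It therefore induces a $C^1$ embedding of the compact manifold $G\backslash O(H)$,
and such an embedding is bi-Lipschitz. Thus the distance from $A_s$ to $\A$ is $O(s)$.
Write $A_s=e^{sW_s}B_s$, where $B_s\in\A$ and $W_s$ is a bounded family of skew-symmetric operators.
Choose a sequence $s\downarrow0$ along which $B_s\to A\in\A$ and $W_s\to W$.

For all $x'\in S_\xi$ and $z\in H$ we have
$$
 g\bigl(R_s(x'+sz)\bigr)-g(x')
 =f\bigl(R_se^{sW_s}B_s(x'+sz)\bigr)-f(B_sx')+c(R_s\xi)-c(\xi).
$$
Fix $x\in S_\xi$, put $y=Ax$, divide by $s$ and pass to the limit along our sequence.
The choice $x'=x$ and the last formula in \eqref{e:regular} for $f$ yield
$$
 g'\bigl(x;z-(v\cdot x)\xi\bigr)\le f'\bigl(y;Az+Wy-(v\cdot y)\xi\bigr)+c'(\xi;v).
$$
The choice $x'=B_s^{-1}y$ and the same formula for $g$ yield the opposite inequality.
Taking the infimum over $z\in H$ and using \eqref{e:support}, we get \eqref{e:var} with $A_v=A$.
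\end{proof}

\begin{lemma}\label{l:dc}
The function $c$ is differentiable everywhere. There is a countable set $\K\subset S$
such that $\nabla c$ is continuous at every point of $S\setminus\K$.
\end{lemma}

\begin{proof}
We may assume that $f$ and $g$ are semiconvex. By \eqref{e:dc}, the function
$v\mapsto c'(\xi;v)$ is the sum of a linear function and
$\int|v\cdot y|\,d\mu_1(y)$, where $\mu_1$ is an even signed measure on $S_\xi$
with a bounded density.

Now let $O$ and $O'$ be the sets \eqref{e:orbits} for some tangency point.
Integrating \eqref{e:var} over $O'$ shows that $c'(\xi;v)$ is also
the sum of a linear function and $\int|v\cdot y|\,d\mu_2(y)$, where $\mu_2$ is
an even signed measure on $O\cup O'$.
The cosine transform is injective on even measures \cite[\S3.4]{Groemer}, so $\mu_1=\mu_2$.
Since $f|_{S_\xi}$ is not constant, $O$ and $O'$ are submanifolds of positive codimension in~$S_\xi$.
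Therefore $\mu_1=\mu_2=0$ and $c'(\xi;\cdot)$ is linear.
Being Lipschitz, $c$ is differentiable at~$\xi$.

Let $\K$ be the set of all $\xi$ such that $f$ or $g$, as a function on $S$,
is non-differentiable at the points of a subset of $S_\xi$ of positive $(k-1)$-dimensional measure.
Distinct great spheres meet in null sets, so the $\sigma$-finiteness mentioned above
implies that $\K$ is countable. At a point $\xi\notin\K$,
continuity of $\nabla c$ follows from \eqref{e:dc} by dominated convergence.
\end{proof}

\section{Tangency points and critical points}
\label{sec:tan}

If the map $A_v$ in Lemma~\ref{l:var} did not depend on $v$, we would have
$J_g(x)=J_f(Ax)+\nabla c(\xi)$.
The next proposition collects the consequences of this identity that we need,
and proves them without that assumption.
For a set $Y\subset S$ we denote by $\R Y$ the union of the lines $\R y$, $y\in Y$.

\begin{prop}\label{p:tan}
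Let $\xi\in S$ and $\ga=\nabla c(\xi)$. Let $y_0$ be a tangency point of $f$ and $\xi^\perp$,
and let $O,O'$ be the associated sets \eqref{e:orbits}.
\begin{enumerate}
\item[(a)] If $y_0$ is critical for $f$ and $\ga\ne0$, then $\ga/|\ga|\in O'$.
\item[(b)] If $O'$ contains no critical points of $g$, then $\ga+J_f(y_0)\subset\R O'$.
\item[(c)] If $\ga=0$ and $y_0$ is not critical for $f$, then $y_0\in O'$.
That is, $Ay_0=y_0$ for some $A\in\A$.
\item[(d)] If $\ga=0$ and $O$ contains no critical points of $f$,
then $O'$ contains no critical points of~$g$.
\end{enumerate}
\end{prop}

The statements are unaffected by the change of $(f,g)$ to $(-f,-g)$,
so in the proof we assume that $f$ and $g$ are semiconvex. Put
$$
 J(y)=\ga+J_f(y)\quad(y\in O),\qquad J'(x)=J_g(x)\quad(x\in O').
$$
These are two families of segments with compact graphs. The segments of the first family lie on lines
through $\ga$, and those of the second on lines through~0.
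By Lemmas \ref{l:var} and~\ref{l:dc}, for every $v\in H$ there is a measure-preserving
isometry $A_v\co O'\to O$ such that
\be\label{e:segments}
 h_{J(A_vx)}(v)=h_{J'(x)}(v)\qquad\text{for all $x\in O'$}.
\ee
The two families exchange roles if the origin is moved to~$\ga$.

\begin{lemma}\label{l:ends}
There is a compact set $X\subset\bigcup_yJ(y)\cap\bigcup_xJ'(x)$
which contains both endpoints of almost every segment of each family
and meets every segment of each family.
\end{lemma}

\begin{proof}
Place unit masses at the two endpoints of $J(y)$ and average over $y\in O$.
This defines a measure $\nu$ on $H$; define $\nu'$ similarly using $J'$.
The values of the function $z\mapsto z\cdot v$ at the endpoints of a segment $J$ are
$h_J(v)$ and $-h_J(-v)$. By \eqref{e:segments}, applied to $v$ and $-v$,
the measures $\nu$ and $\nu'$ have the same one-dimensional projections.
Hence they have the same Fourier transform and $\nu=\nu'$.
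Let $X$ be the support of this measure. The remaining claims hold because the graphs are compact
and sets of full measure are dense in $O$ and~$O'$.
\end{proof}

Let $Y\subset O$ be the support of the measure $\operatorname{length}(J(y))\,dy$.
Define $Y'\subset O'$ similarly.

\begin{lemma}\label{l:long}
If $\ga\ne0$, then $Y=Y'$. If in addition $Y\ne\emptyset$, then $\ga+\R Y=\R Y$;
in particular $\ga\in\R O'$.
\end{lemma}

\begin{proof}
To a segment $J=z_0+[a,b]\,y$, where $|y|=1$, we assign the tempered distribution
$$
 T_J(\psi)=\mathrm{p.v.}\int_\R\psi(z_0+sy)\Bigl(\frac1{s-b}-\frac1{s-a}\Bigr)\,ds
$$
on~$H$. Since $\mathrm{p.v.}\int e^{is\tau}\frac{ds}{s}=\pi i\operatorname{sign}\tau$,
its Fourier transform is
$$
 \widehat T_J(v)=\pi i\bigl(e^{ih_J(v)}-e^{-ih_J(-v)}\bigr).
$$
By \eqref{e:segments}, the averages of $T_{J(y)}$ over $O$ and of $T_{J'(x)}$ over $O'$ coincide.
Outside $J$, the distribution $T_J$ is the measure on the line $z_0+\R y$ with nonnegative density
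$\frac{b-a}{(s-a)(s-b)}$. Comparing the supports of the two averages,
we see that the sets $\ga+\R Y$ and $\R Y'$ coincide outside a large ball.

In particular they have the same asymptotic directions, so $Y=Y'$.
Moreover $z\pm\ga\in\R Y$ for all sufficiently long vectors $z\in\R Y$.
By scaling, there is $\delta>0$ such that $z+\ep\ga\in\R Y$ whenever $z\in\R Y$ and $|\ep|\le\delta|z|$.
Iteration shows that $\R Y$ contains the line $z+\R\ga$ for every $z\in\R Y\setminus\R\ga$.
For nonzero $z\in\R Y\cap\R\ga$ this is trivially true. As $\R Y$ is closed, the lemma follows.
\end{proof}

\begin{lemma}\label{l:point}
Suppose that $\ga\ne0$ and $0\notin X$. If $y\in O\setminus Y$ is not proportional to~$\ga$,
then $J(y)$ is a single point.
\end{lemma}

\begin{proof}
For almost every $y'$ near $y$ the segment $J(y')$ is a point $P(y')$.
By compactness there is $P\in J(y)$ such that every neighborhood of $(y,P)$
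contains $(y',P(y'))$ for a set of $y'$ of positive measure.
Suppose that $J(y)$ contains a point $Q\ne P$.
The line $\ga+\R y$ does not pass through 0, so there is $v\in H$ with $v\cdot P=0<v\cdot Q$.

Choose $y_j\to y$ such that $J(y_j)=\{P(y_j)\}$, $P(y_j)\to P$, and both endpoints of $J'(x_j)$
belong to $X$, where $x_j=A_v^{-1}y_j$.
By \eqref{e:segments}, $h_{J'(x_j)}(v)\to0$.
On the other hand $|h_{J'(x_j)}(v)|\ge\operatorname{dist}(0,X)\,|v\cdot x_j|$.
Hence the point $x=A_v^{-1}y$ is orthogonal to~$v$.
Then $0=h_{J'(x)}(v)=h_{J(y)}(v)\ge v\cdot Q>0$, which is absurd.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{p:tan}]
(a) We are given that $\ga\in J(y_0)$. Suppose that $\ga\notin\R O'$.
Then $\ga\notin X$, and $Y=Y'=\emptyset$ by Lemma~\ref{l:long}.
Lemma~\ref{l:point}, with the two families interchanged, shows that every $J'(x)$ is a point.
This point depends continuously on $x$ because the graph is compact.
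By \eqref{e:segments}, $h_{J(y)}(v)$ is continuous in $y$ for every~$v$.
The continuous function $y\mapsto h_{J(y)}(v)+h_{J(y)}(-v)$ vanishes almost everywhere, hence everywhere.
Thus $J(y_0)=\{\ga\}$, and $\ga\in X$ by Lemma~\ref{l:ends}. This is a contradiction.

(b) No segment $J'(x)$ contains 0, so $X\subset\R O'\setminus\{0\}$.
Recall that $J(y_0)$ meets~$X$. This proves the claim if $J(y_0)$ is a point or lies on a line through~0.
Otherwise $\ga\ne0$ and $y_0\in Y$ by Lemma~\ref{l:point}.
Then $J(y_0)\subset\ga+\R Y=\R Y'\subset\R O'$ by Lemma~\ref{l:long}.

(c) The segment $J(y_0)\subset\R y_0\setminus\{0\}$ meets $X\subset\R O'$.

(d) No segment $J(y)$ contains 0, so $\delta=\operatorname{dist}(0,X)>0$.
Pick $v\in H$ such that $v^\perp$ meets $O$ and $O'$ in null sets.
For almost every $y$ exactly one of the two numbers $h_{J(y)}(\pm v)$ is positive.
For almost every $x$ the endpoints of $J'(x)$ are nonzero, so at least one of the numbers
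$h_{J'(x)}(\pm v)$ is positive, and both are positive if $0\in J'(x)$.
By \eqref{e:segments} the average number of positive values is the same for the two families.
Hence $0\notin J'(x)$ for almost all~$x$.

Now let $x\in O'$ be arbitrary. Choose $x_j\to x$ such that $J'(x_j)$ does not contain 0
and has its endpoints in~$X$. For one of the vectors $w=\pm x$ we have
$h_{J'(x_j)}(w)\le-\delta/2$ along a subsequence.
By \eqref{e:segments} and compactness of the graph, $J(A_wx)$ contains a point $P$ with $P\cdot w<0$.
All points of this segment are positive multiples of~$P$.
So $h_{J'(x)}(w)=h_{J(A_wx)}(w)<0$, and $0\notin J'(x)$.
\end{proof}

We derive two corollaries from part (a). The first of them is what fails for the Petty--McKinney bodies.

\begin{cor}\label{c:two}
There is a number $c_*$ with the following property.
If $S_\xi$ contains critical points $P,Q$ of $f$ with $f(P)\ne f(Q)$,
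then $\nabla c(\xi)=0$ and $c(\xi)=c_*$.
\end{cor}

\begin{proof}
If $\ga=\nabla c(\xi)\ne0$, then by Proposition~\ref{p:tan}(a) the value $g(\ga/|\ga|)$
equals both $f(P)+c(\xi)$ and $f(Q)+c(\xi)$, which is impossible.
Thus $\nabla c$ vanishes on $S_P\cap S_Q$.
This sphere has dimension $k-2\ge1$, so $c$ takes a single value $c(P,Q)$ on it.
Let $f(P)>f(Q)$, and let $P_0$ and $Q_0$ be a fixed maximum point and a fixed minimum point of $f$ on~$S$.
As $k\ge3$, any three vectors lie in a hyperplane. Hence $c(P,Q)=c(P_0,Q)=c(P_0,Q_0)$.
\end{proof}

The second corollary replaces Sard's theorem, which is not available for semiconvex functions.

\begin{cor}\label{c:sard}
Let $\Lambda$ be the set of all values $g(P)$, where $P$ is a critical point of $g$
lying on a sphere $S_\xi$ with $\xi\notin\K$ and $\nabla c(\xi)\ne0$.
Then $\Lambda$ has measure zero.
\end{cor}

\begin{proof}
Fix such $P$ and~$\xi$. By Lemma~\ref{l:dc}, $\nabla c\ne0$ near~$\xi$.
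Let $P_1,P_2$ be critical points of $g$ in a small neighborhood of $P$, with $g(P_1)\ne g(P_2)$.
By Corollary~\ref{c:two} for the pair $(g,f)$, no unit vector close to $\xi$ is orthogonal
to both $P_1$ and~$P_2$. The vectors $P_1$ and $(P_1-P_2)/|P_1-P_2|$ are almost orthonormal
and the first of them is almost orthogonal to~$\xi$. Therefore
$|\xi\cdot(P_1-P_2)|\ge\delta|P_1-P_2|$ for some $\delta>0$ independent of $P_1,P_2$.
Now \eqref{e:semiconvex} gives
$$
 |g(P_1)-g(P_2)|\le C|P_1-P_2|^2\le C\delta^{-2}|\xi\cdot P_1-\xi\cdot P_2|^2 .
$$
Divide the critical points near $P$ into $N$ groups by cutting the range of their $\xi$-coordinate
into $N$ equal intervals. We see that their values are covered by $N$ intervals of length $O(N^{-2})$.
So these values form a null set. Countably many such neighborhoods cover all the points in question.
\end{proof}

\section{A minimax function}
\label{sec:minimax}

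Let $M=\max c$ and $\M=\{\xi\in S:c(\xi)=M\}$. By Lemma~\ref{l:dc}, $\nabla c=0$ on~$\M$.
The goal of this section is the following inequality.

\begin{prop}\label{p:ineq}
Let $\xi_0\in\M$ and let $T$ be the set of minimum points of $f|_{S_{\xi_0}}$.
Suppose that $T$ contains no critical points of~$f$.
Then $g\le f+M$ in a neighborhood of $T$ in~$S$.
\end{prop}

For a pair $w=(\xi,y)$ of orthogonal unit vectors put $\Phi(w)=f(y)+c(\xi)$.
For $x\in S$ consider the closed manifold
$$
 N_x=\{(\xi,y):\ \xi\in S_x,\ y\in S_\xi\}.
$$
We call a compact set $E\subset N_x$ \textit{essential} if the projection
$E\to S_x$, $(\xi,y)\mapsto\xi$, is not null-homotopic.
Isotopies of $N_x$ preserve this property, and a rotation $R$ maps essential subsets of $N_x$
to essential subsets of $N_{Rx}$. Define
$$
 u(x)=\inf\bigl\{\max_E\Phi:\ E\subset N_x\text{ is essential}\bigr\}.
$$
Using rotations we see that $u$ is Lipschitz. The set $S_x\times\{x\}$ is essential, so
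\be\label{e:upper}
 u\le f+M.
\ee

\begin{lemma}\label{l:const}
The function $u$ is locally constant on the open set $\{u\ne g\}$.
\end{lemma}

\begin{proof}
It suffices to show that $du=0$ almost everywhere on this set.
The differential of a Lipschitz function vanishes almost everywhere on the preimage of a null set,
in particular on $u^{-1}(\Lambda)$. So we only need to consider a point $x$ such that
$u$ and $f$ are differentiable at $x$, $S_x\cap\K=\emptyset$, and the value $t=u(x)$ satisfies
$t\ne g(x)$ and $t\notin\Lambda$.

Let $w=(\xi,y)\in N_x$ be such that $\Phi(w)=t$. Put $\ga=\nabla c(\xi)$, and for $p\in\pd f(y)$ put
$$
 \ell_p(\dot\xi,\dot y)=\ga\cdot\dot\xi+p\cdot\dot y .
$$
We claim that if $\ell_p$ vanishes on $T_wN_x$, then it vanishes on the whole tangent space
to the manifold of orthonormal pairs.
Variations with $\dot\xi=0$ show that $p=\sigma\xi$ for some $\sigma\in\R$.
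Thus $y$ is a tangency point of $f$ and~$\xi^\perp$. Let $O'$ be its set \eqref{e:orbits}.
We have $g=t$ on $O'$, hence $x\notin O'$.
Since $\xi\cdot\dot y=-y\cdot\dot\xi$, we have
$$
 \ell_p(\dot\xi,\dot y)=\eta\cdot\dot\xi,\qquad\text{where}\quad \eta=\ga-\sigma y\in\ga+J_f(y).
$$
This vanishes for all $\dot\xi$ orthogonal to $\xi$ and $x$, so $\eta\in\R x$.
Suppose that $\eta\ne0$.
If $\ga\ne0$, then $O'$ contains no critical points of $g$ because $t\notin\Lambda$,
and Proposition~\ref{p:tan}(b) gives $x\in O'$.
If $\ga=0$, then $y=\pm x$ and $\sigma\ne0$. As $f$ is differentiable at $x$, the point $y$
is not critical, and Proposition~\ref{p:tan}(c) gives $x\in O'$ again.
Therefore $\eta=0$, which proves the claim.

Fix a skew-symmetric operator $\Omega$ on $\R^{k+1}$ and $\ep>0$,
and write $\Omega w=(\Omega\xi,\Omega y)$. By the claim and the minimax theorem,
$$
 \inf_{Z\in T_wN_x}\ \max_{p\in\pd f(y)}\ell_p(\Omega w+Z)
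 =\max_{p\in\pd f(y)}\ \inf_{Z\in T_wN_x}\ell_p(\Omega w+Z)\le0 .
$$
The condition $\max_p\ell_p(\Omega w+Z)<\ep$ is convex in~$Z$.
It is stable under small perturbations, since the graph of $\pd f$ is compact and
$\nabla c$ is continuous at the points of~$S_x$.
A partition of unity yields a smooth vector field $Z$ on $N_x$ satisfying this condition
at all points where $\Phi=t$. Let $\phi_s$ be its flow.

By compactness there is $\delta>0$ such that, for every $w\in N_x$, the Lipschitz function
$s\mapsto\Phi(e^{s\Omega}\phi_s(w))$ has derivative less than $\ep$ at almost all $s\in[0,\delta]$
at which its value is within $\delta$ of~$t$. Consequently
$$
 \Phi(e^{s\Omega}\phi_s(w))\le\max\{\Phi(w),t\}+\ep s
$$
if $\Phi(w)<t+\delta/2$ and $0\le s\le\min\{\delta,\delta/2\ep\}$.
Applying this to almost optimal essential sets we get $u(e^{s\Omega}x)\le t+\ep s$ for these~$s$.
Since $\Omega$ and $\ep$ are arbitrary, $d_xu=0$.
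\end{proof}

Let $\xi_0$ and $T$ be as in Proposition~\ref{p:ineq}. Fix $y_0\in T$ and put
$a=f(y_0)$ and $t_0=a+M$. By \eqref{e:upper}, $u(y_0)\le t_0$.

\begin{lemma}\label{l:lower}
Every neighborhood of $y_0$ contains a point $x$ with $u(x)=g(x)>t_0$.
\end{lemma}

\begin{proof}
Since $T$ contains no critical points, there is a smooth vector field $Z$ on $S$ such that
$p\cdot Z(y)\le-1$ for all $y$ near $T$ and all $p\in\pd f(y)$.
As $f$ is even, we can arrange that $Z(y)=\Omega y$ near $\pm y_0$, for a skew-symmetric operator~$\Omega$.
Let $\phi_s$ be the flow of $Z$, let $R_s=e^{s\Omega}$, and put $x_s=R_{-s}y_0$ for small $s>0$.

Define $\pi_s\co N_{x_s}\to S_{y_0}$ as follows: $\pi_s(\xi,y)$ is the normalized orthogonal
projection of $R_s\xi$ to the orthogonal complement of the vectors $y_0$ and $\phi_s(y)$.
For $y$ in a fixed neighborhood of $\pm y_0$ we have $\phi_s(y)=R_sy$, and hence $\pi_s(\xi,y)=R_s\xi$.
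Outside a smaller neighborhood, the angle between the lines $\R y_0$ and $\R\phi_s(y)$ is bounded below,
while $R_s\xi\cdot y_0=0$ and $R_s\xi\cdot\phi_s(y)=O(s)$.
Thus $\pi_s$ is continuous and $\pi_s(\xi,y)=R_s\xi+O(s)$ uniformly.
In particular $\pi_s$ is homotopic to the map $(\xi,y)\mapsto R_s\xi$.

It follows that $\pi_s$ maps every essential set $E\subset N_{x_s}$ onto $S_{y_0}$.
Take $(\xi,y)\in E$ with $\pi_s(\xi,y)=\xi_0$. Then $\phi_s(y)\in S_{\xi_0}$.
If $\phi_s(y)$ lies in a small fixed neighborhood of $T$, then $f(y)\ge f(\phi_s(y))+s\ge a+s$.
Otherwise $f(\phi_s(y))-a$ is bounded below by a positive constant,
and again $f(y)\ge a+s$ for small~$s$.
Further, $|\xi-\xi_0|=O(s)$ and $\nabla c(\xi_0)=0$, so $c(\xi)=M-o(s)$.
These estimates do not depend on $E$. Therefore $u(x_s)\ge t_0+s-o(s)>t_0$ for small $s>0$.

Since $u(y_0)\le t_0$, the function $u$ takes uncountably many values greater than $t_0$
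in every neighborhood of~$y_0$. By Lemma~\ref{l:const} it takes only countably many values
on the set $\{u\ne g\}$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{p:ineq}]
The orbit $O$ of $y_0$ is contained in~$T$. By Proposition~\ref{p:tan}(c),(d),
we have $g(y_0)=t_0$ and $y_0$ is not critical for~$g$.
Hence $g$ strictly increases along the flow of some smooth vector field near~$y_0$.
Let $z$ be the image of $y_0$ under this flow at a small positive time.
There is a neighborhood $U$ of $y_0$ such that every $x\in U$ is joined to $z$ by a path on which $g\ge g(x)$:
first follow the flow, then take a short arc to~$z$.

If $u$ takes a value $b<g(x)$ somewhere on such a path, then $u=b$ on the whole path.
Indeed, by Lemma~\ref{l:const} the part of the path where $u=b$ is open and closed.
Thus for every $x\in U$
\be\label{e:path}
 \min\{u(x),g(x)\}=\min\{u(z),g(x)\}.
\ee
Substituting the point from Lemma~\ref{l:lower} into \eqref{e:path} gives $u(z)>t_0$.
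For all $x$ close enough to $y_0$ we now have $g(x)<u(z)$, and \eqref{e:path} gives $g(x)\le u(x)$.
By \eqref{e:upper}, $g\le f+M$ near~$y_0$. As $y_0\in T$ was arbitrary, the proposition follows.
\end{proof}

\section{The maximum principle}
\label{sec:max}

In this section we strengthen the inequality of Proposition~\ref{p:ineq} to an equality
on a large enough set and obtain the following result.

\begin{prop}\label{p:open}
Under the assumptions of Proposition~\ref{p:ineq}, $\xi_0$ is an interior point of~$\M$.
\end{prop}

Fix $y_0\in T$. Choose a small $r>0$ such that the spherical cap of radius $3r$ centered at $y_0$
contains no critical points of $f$ and $g\le f+M$ on this cap.
Let $B$ be the concentric open cap of radius $r$ and
$$
 F=\{x\in B:g(x)=f(x)+M\}.
$$

\begin{lemma}\label{l:planes}
The set $F$ contains $S_{\xi_0}\cap B$. For every $x\in F$ there is $\xi\in S_x$
such that $\pd f(x)$ contains a multiple of $\xi$ and $S_\xi\cap B\subset F$.
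\end{lemma}

\begin{proof}
Suppose first that $\xi\in\M$ and $x\in B$ is a tangency point of $f$ and~$\xi^\perp$.
By Proposition~\ref{p:tan}(c) we have $g=f\circ A+M$ on $S_\xi$ for an orthogonal map $A$ fixing~$x$.
Hence $g$ and $f+M$ have the same integral over the cap of radius $2r$ in $S_\xi$ centered at~$x$.
Since $g\le f+M$ on this cap, the two functions coincide there, and so $S_\xi\cap B\subset F$.
In particular this applies to $\xi_0$ and~$y_0$.

It remains to show that every $x\in F$ is a tangency point of $f$ and $\xi^\perp$ for some $\xi\in\M\cap S_x$.
We may assume that $r$ is so small that $g\le u$ on $B$, see the proof of Proposition~\ref{p:ineq}.
Then $u(x)=f(x)+M$. Suppose that no such $\xi$ exists.
For each $\xi\in\M\cap S_x$ the convex set $\pd f(x)$ is then disjoint from $\R\xi$,
so there is a vector $z(\xi)$, orthogonal to $\xi$ and $x$, with $p\cdot z(\xi)<0$ for all $p\in\pd f(x)$.
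By a partition of unity we may take $z$ to be a continuous tangent vector field on the whole of~$S_x$.
The set
$$
 E=\Bigl\{\Bigl(\xi,\frac{x+\ep z(\xi)}{|x+\ep z(\xi)|}\Bigr):\ \xi\in S_x\Bigr\}
$$
is essential. For small $\ep>0$ we have $\Phi<f(x)+M$ on~$E$.
Indeed, for $\xi$ in a fixed neighborhood of $\M\cap S_x$ the value of $f$ has decreased,
and outside this neighborhood $c(\xi)$ is bounded away from~$M$.
This contradicts the equality $u(x)=f(x)+M$.
\end{proof}

\begin{lemma}\label{l:interior}
If $x_0\in S_{\xi_0}\cap B$ is not a local extremum point of $f|_{S_{\xi_0}}$,
then $F$ contains a neighborhood of $x_0$ in~$S$.
\end{lemma}

\begin{proof}
By central projection we identify $B$ with a Euclidean ball in $\R^k$,
so that the spheres $S_\xi$ become hyperplanes.
Let $D$ be a connected component of $B\setminus F$ and $\Sigma=\pd D\cap B$.
For each $b\in\Sigma\subset F$, Lemma~\ref{l:planes} gives a hyperplane through $b$ disjoint from~$D$.
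So $D$ lies in an open half-space bounded by this hyperplane.
The intersection of $B$ with all these half-spaces is a convex set which contains $D$ and misses~$\Sigma$.
It therefore equals $D$, and $D$ is convex.

Let $b(s)$ be a Lipschitz path in $\Sigma$, and let $s$ be a point where both $b$ and $f\circ b$
are differentiable. By \eqref{e:regular}, applied to $f$ or $-f$, we have
$(f\circ b)'(s)=p\cdot\dot b(s)$ for every $p\in\pd f(b(s))$.
The velocity $\dot b(s)$ is tangent to every supporting hyperplane of $D$ at $b(s)$,
in particular to the one from Lemma~\ref{l:planes}. Hence $(f\circ b)'(s)=0$.
Thus $f$ is locally constant on~$\Sigma$.
Since $f$ has no critical points in $B$, its level sets in $B$ are Lipschitz hypersurfaces.
By invariance of domain, each component of $\Sigma$ is an entire component of a level set of $f|_B$.

Near $x_0$ the function $f$ is strictly monotone in some direction, and its level sets are graphs
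over a common disc. So there is a ball $B'\subset B$ centered at $x_0$ which meets at most one
component of each level set of $f|_B$. The hyperplane $S_{\xi_0}$ divides $B'$ into two open halves.
Since $x_0$ is not a local extremum point on this hyperplane, $f$ takes all values close to $f(x_0)$
in each of the halves.

Suppose that the lemma is false. As $x_0\in F$, there are components $D$ of $B\setminus F$
with boundary points $b$ arbitrarily close to~$x_0$. For such $D$ and $b$, the boundary $\pd D$
contains $B'\cap\{f=f(b)\}$, and hence it has points strictly on both sides of~$S_{\xi_0}$.
This is impossible because $D$ is connected and $S_{\xi_0}\cap B\subset F$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{p:open}]
Let $T'$ be the set of minimum points of $g|_{S_{\xi_0}}$.
It is isometric to $T$ by \eqref{e:main} and contains $T$ by Proposition~\ref{p:tan}(c).
A compact metric space is not isometric to a proper subset of itself, so $T'=T$.

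Cover $T$ by finitely many caps $B$ as above, and let $U$ be their union.
By Lemma~\ref{l:planes}, $g=f+M$ on $U\cap S_{\xi_0}$.
The values of $f|_{S_{\xi_0}}$ at its local extremum points form a countable set.
Choose a number $b$ outside this set, slightly greater than $\min_{S_{\xi_0}}f$.
Then $b<\max_{S_{\xi_0}}f$, and both functions $f$ and $g-M$ are greater than $b$ on $S_{\xi_0}\setminus U$.

By Lemma~\ref{l:interior}, the functions $f-b$ and $g-M-b$ coincide on a neighborhood in $S$ of the set
$S_{\xi_0}\cap\{f=b\}$. At all other points of $S_{\xi_0}$ they are nonzero and have the same sign.
By compactness, for all $\xi$ close to $\xi_0$,
$$
 S_\xi\cap\{f\le b\}=S_\xi\cap\{g\le b+M\}.
$$
By \eqref{e:main}, the set on the right has the same measure as $S_\xi\cap\{f\le b+M-c(\xi)\}$.
Hence the open subset $\{b<f<b+M-c(\xi)\}$ of $S_\xi$ is empty.
But $S_\xi$ is connected and $f$ takes values on both sides of $b$ on it. Therefore $c(\xi)=M$.
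\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:functions}]
As explained in Section~\ref{sec:var}, we have to show that there is no admissible pair $(f,g)$.
Suppose that there is one. Since $c$ is not constant, its maximum or its minimum differs
from the number $c_*$ of Corollary~\ref{c:two}. Replacing the pair by $(-f,-g)$ if necessary,
we may assume that $M\ne c_*$. The set $\M$ is closed, nonempty and different from $S$,
so it has a non-interior point~$\xi_0$.

The restriction $f|_{S_{\xi_0}}$ is not constant. By Corollary~\ref{c:two}, its set of minimum points
or its set of maximum points contains no critical points of~$f$.
The first case contradicts Proposition~\ref{p:open}.
In the second case, Proposition~\ref{p:tan}(d) shows that the set of maximum points of $g|_{S_{\xi_0}}$
contains no critical points of~$g$. This contradicts Proposition~\ref{p:open} for the pair $(-g,-f)$,
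which has the same function~$c$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:main}']
Any two vectors lie in a subspace of dimension $k+1$, so we may assume that $V=\R^{k+1}$.
The logarithm of a positive convex function $\rho$ is semiconvex. Indeed, for $p\in\pd\rho(y)$
we have, locally uniformly,
$$
 \log\rho(y')\ge\log\rho(y)+\frac{p\cdot(y'-y)}{\rho(y)}-C|y'-y|^2 .
$$
Thus the even functions $f(x)=\log(\|x\|_1/|x|)$ and $g(x)=\log(\|x\|_2/|x|)$ are semiconvex.
They satisfy \eqref{e:main}, and $g-f$ is constant by Theorem~\ref{t:functions}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:ratio}]
The linear part of a similarity from $K|H$ to $L|H$ sends $(K-K)|H$ to $(L-L)|H$.
By Theorem~\ref{t:main}, $L-L=\lambda(K-K)$ for some $\lambda>0$.
Comparing the diameters of the projections we get $\lambda(H)=\lambda$ for all~$H$.

In the case of sections, let $\rho$ be the gauge function of $K$ and put
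$$
 f(x)=\log\rho(x)+\log\rho(-x)-2\log|x| .
$$
Define $g$ in the same way using~$L$. On every subspace of dimension $k+1$ these functions satisfy
the assumptions of Theorem~\ref{t:functions}, with $c=-2\log\lambda(H)$ on a hyperplane~$H$.
Hence $g-f$ is constant, and so is $\lambda(H)$.
\end{proof}

\end{document}
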